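\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\K}{\mathbb K}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}

\title{Hecke operators along curves and vertex algebras\\ of toric Calabi--Yau $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rap\v c\'ak, Soibelman, Yang and Zhao obtained the vertex algebra at the corner from Hecke operators on spiked instantons in $\C^3$, and conjectured that the same happens on toric Calabi--Yau $3$-folds. We prove this, in the fixed point model of localized equivariant cohomology, for every smooth toric Calabi--Yau $3$-fold $X$ and every effective toric divisor $D$. Compact components and arbitrary multiplicities are allowed. Hecke modifications along the compact toric curves give mutually local fields. They glue the corner algebras of the charts into a vertex superalgebra of central charge $D^3+c_2(X)D$, which acts irreducibly.
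\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations from mathematics}

By \cite{MO,SV}, the $\W$-algebra of $\mathfrak{gl}(r)$ acts on the localized equivariant cohomology of rank $r$ instantons on $\C^2$. Rap\v c\'ak, Soibelman, Yang and Zhao \cite{RSYZ} replaced $r\C^2$ by an arbitrary toric divisor in $\C^3$. They showed that the double of the spherical Cohomological Hall algebra (COHA) of points \cite{KS} acts through the corner algebra $\W_{r_1,r_2,r_3}$ of \cite{GR}. They conjectured that every toric divisor $D$ in a toric Calabi--Yau $3$-fold $X$ has a vertex algebra $\W_{X,D}$ which comes from the Hall algebra of $X$ in the same way (\cite{RSYZ}, Conjecture 1.1.1 and the discussion after it).

Modifications of sheaves at points give one corner algebra for each chart of $X$. The difficulty lies in the compact curves. A modification along a curve changes the first Chern class. It can take place on any component of $D$ containing the curve, and it interacts with all components through the two fixed points of the curve. One has to show that these operators are modes of mutually local fields.

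The closest earlier work is by Butson and Rap\v c\'ak \cite{BR,Bu}. They construct Hall algebra actions for a class of small toric resolutions. Butson defines candidate vertex algebras by screening operators, proves the geometric conjecture for reduced irreducible $D$, and gives further examples and partial results. The rank one case goes back to \cite[Ch.~9]{Nak}. Gluing of affine Yangians in box-counting representations is studied in \cite{GLPZ,LL}.

We treat all pairs $(X,D)$. Our main result, Theorem \ref{main}, says that the Hecke operators along compact toric curves become mutually local fields after multiplication by an explicit Heisenberg exponential. Together with the corner algebras they generate a vertex superalgebra $\W_{X,D}$. It does not depend on the framing parameters, and the localized cohomology is an irreducible module over it.

\begin{rmk}\rm
Here is the precise scope of the result. We invert the equivariant parameters, as does the proof of the main theorem of \cite{RSYZ}. Our module is assembled from the critical cohomology of spiked instantons in the charts, and it has a basis of torus-fixed sheaves on $X$. The operators along curves are \emph{defined} by their localization formula in this basis. We do not construct a vanishing cycle sheaf on a global moduli stack. We also do not compute the character of $\W_{X,D}$, or compare it with the screening kernels of \cite{Bu}.
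\end{rmk}

Several ideas are borrowed. Vertex operators whose matrix elements are Euler classes of Ext groups appear in \cite{AFLT,CO}. The identities of \S\ref{ward} follow the method which Negu\c t \cite{Ne} used for $r\C^2$. One step rests on Kajihara's Euler transformation \cite{Ka}, whose relation to wall-crossing is explained in \cite{OS}.

\subsection{Motivations from physics}

The AGT correspondence \cite{AGT} predicts a chiral algebra for $M5$-branes wrapping $D$, acting on the bound states of $D0$-, $D2$- and $D4$-branes; see also \cite{FG}. Proch\'azka and Rap\v c\'ak \cite{PR} proposed to build it from the toric diagram. Each vertex contributes a corner algebra, and each internal edge contributes a pair of gluing fields which are degenerate at both ends. In our construction the gluing fields are the operators which create and annihilate a $D2$-brane.

\subsection{Contents of the paper}

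In \S\ref{hecke} we define the module and the Hecke operators. In \S\ref{result} we recall the corner algebra and state the main result. Locality is proved in \S\S\ref{currents}--\ref{pm}, and the proof is completed in \S\ref{end}. Appendix \ref{app} contains a commutator computation.

\section{Sheaves on a toric divisor and Hecke operators}\label{hecke}

\subsection{Fixed sheaves}

Let $X$ be a smooth toric Calabi--Yau $3$-fold covered by charts $\C^3$. Its fan is the cone over a finite complex of unimodular lattice triangles in the plane. Let ${\bf T}\simeq(\C^*)^2$ be the torus preserving the volume form, and let $\Bbbk$ be the fraction field of $H^*_{\bf T}({\rm pt})$.

We call fixed points \emph{vertices}, compact toric curves \emph{edges}, and prime toric divisors \emph{faces}. At a vertex we have coordinates $x_1,x_2,x_3$ of weights $\e_1,\e_2,\e_3$, with $\e_1+\e_2+\e_3=0$. Put $q_\mu=e^{\e_\mu}$ and $\sigma=\e_1\e_2\e_3$.

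An edge $C$ lies in two faces $S,S'$. If its self-intersection in $S$ is $m$, then its self-intersection in $S'$ is $S\cdot C=K_S\cdot C=-m-2$. Hence $p_C=m\bmod 2$ depends only on $C$. Two distinct edges share at most one vertex, and if they do share one, they lie in a common face.

Write $D=S_1+\dots+S_r$, where the $S_i$ are faces, possibly repeated. We call the indices $i$ \emph{sheets}. At a vertex $v\in S_i$ let $\e_{(i)}$ be the weight of the equation of $S_i$, and put $D_v=\sum_{S_i\ni v}\e_{(i)}$. Introduce framing parameters $a_1,\dots,a_r$ and the field $\K=\Bbbk(a_1,\dots,a_r)$. Fix equivariant line bundles $\mathcal L_i$ on $S_i$. Let $\Lambda$ be the free abelian group on the pairs $\alpha=(C,i)$, where $C\subset S_i$ is an edge.

\begin{defn}\rm
A \emph{fixed sheaf} of \emph{flux} $n\in\Lambda$ is a sum $F=\bigoplus_iF_i$ with
\[
F_i=I_i\otimes\mathcal L_i\Big(\sum_Cn_{C,i}\,C\Big)\otimes e^{a_i},
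\]
where $I_i\subset\OO_{S_i}$ is an invariant ideal of finite colength. It is \emph{primary} if all $I_i=\OO_{S_i}$. Let $V=V_{X,D}$ be the $\K$-vector space with basis $|F\rangle$ indexed by the fixed sheaves, and let $\langle F|$ be the dual basis.
\end{defn}

Sheaves with different equivariant structures are counted as different. We have
\begin{equation}\label{V}
V=\bigoplus_{n\in\Lambda}\ \bigotimes_vV_v(n),
\end{equation}
where $V_v(n)$ is spanned by tuples of partitions, one for each sheet through $v$.

In a chart, $F$ has a basis of monomials with distinct weights. We call them \emph{boxes} and identify each box with its weight. We write $F-x$ and $F+x$ for fixed sheaves obtained by removing or adding a box $x$. The \emph{ray} $[s)$ is the set of boxes $s,s+\e_3,s+2\e_3,\dots$.

\subsection{Euler classes}

For a finite virtual character $Y=\sum m_we^w$ put
\[
\eu(Y)=\prod_{w\ne0}w^{m_w},\qquad Y^\vee=\sum m_we^{-w},\qquad \rk Y=\sum m_w.
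\]
Trivial weights are omitted, so $\eu$ is multiplicative and never zero. If $Y$ has no trivial weight, then $\eu(Y^\vee)=(-1)^{\rk Y}\eu(Y)$. For a rational function $g(u)$ we write $\oint g$ for the sum of its finite residues, which is the coefficient of $u^{-1}$ at infinity.

Let $A_v$ be the character of a sheaf $A$ in the chart at $v$. If $Z$ is $X$, a face or a toric curve, put
\[
\chi_Z(A,B)=\sum_{v\in Z}A_v^\vee B_v\prod_\mu(1-q_\mu^{-1}),
\]
where $x_\mu$ runs over the coordinates on $Z$. For sheaves on $Z$, one of them with compact support, this is the character of $\sum(-1)^k{\rm Ext}^k_Z(A,B)$. For sheaves on a face $S$ we have
\[
\chi_X(A,B)=\chi_S(A,B)-\chi_S(B,A)^\vee,\qquad \chi_S(A,B)^\vee=\chi_S(B,A\otimes K_S).
\]
All our sheaves are sums over the sheets. The form
\[
b(A,B)=\sum_i\chi_{S_i}(A_i,B_i)+\sum_{i<j}\chi_X(A_i,B_j)
\]
is a polarization, that is, $b(A,B)-b(B,A)^\vee=\chi_X(A,B)$.

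Let $\OO_u$ be the skyscraper of weight $u$ at a vertex $v$, and let $S=\{x_1=0\}$. For a sheaf $A$ of dimension $\le2$, and a sheaf $N$ on $S$ of dimension $\le1$, put
\[
\psi_A(u)=\eu\chi_X(\OO_u,A)=\eu(-\chi_X(A,\OO_u)),\qquad R_N(u)=R^S_N(u)=\eu\chi_S(\OO_u,N).
\]
Then $\eu\chi_S(N,\OO_u)=R_N(u+\e_1)$ and $\psi_N(u)=R_N(u)/R_N(u+\e_1)$. For a box $y$ and for a ray,
\begin{equation}\label{R}
R_y(u)=\frac{(u-y)(u-y-\e_1)}{(u-y+\e_2)(u-y+\e_3)},\qquad R_{[s)}(u)=\frac{u-s-\e_1}{u-s+\e_3}.
\end{equation}

We give $V$ a diagonal bilinear form with values $\nu(F)$. We require
\begin{equation}\label{nu}
\nu(F')/\nu(F)=(-1)^{\rk b(N,F)}\eu\big(-b(N,F)-b(F',N)\big)
\end{equation}
whenever $N=F/F'$ has finite length or has the class of one edge. Such a form exists. Indeed, the character in (\ref{nu}) is $b(F',F')-b(F,F)$. The rank of $b(N,F)$ is $\chi(N)$ if $N$ has finite length. If the flux drops by $(C,i)$, it is congruent modulo $2$ to $\chi(N)+c_1(F_i)\cdot C+\sum_{j\ge i}S_j\cdot C$. These signs are consistent because the intersection forms of the $S_i$ are symmetric. Adjoints for this form are denoted by $\dagger$.

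\subsection{Modifications at points}

At a vertex $v$ define operators $e_k$ and $f_k=e_k^\dagger$, $k\ge0$, by
\begin{equation}\label{ef}
\langle F-x|e_k|F\rangle=-\frac{x^k}{\e_{(i)}}\eu b(x,F),\qquad
\langle F|f_k|F-x\rangle=\frac{x^k}{\e_{(i)}}\eu(-b(F-x,x)),
\end{equation}
where $x$ is a generator of $F_i$ at $v$. These two characters have no trivial weight, and $\eu b(x,x)=\e_{(i)}^2/\sigma$. It follows that $\psi_F$ and $\psi_{F-x}$ have simple poles at $x$, and
\begin{equation}\label{res}
\langle F|f_0|F-x\rangle\langle F-x|e_0|F\rangle=\sigma^{-1}\Res_x\psi_F=-\sigma^{-1}\Res_x\psi_{F-x}.
\end{equation}
The commutator $[f_l,e_k]$ is diagonal, with eigenvalue $\sigma^{-1}\oint u^{k+l}\psi_F$.

Formulas (\ref{ef}) describe the tensor product of Fock modules of the affine Yangian of $\mathfrak{gl}(1)$ under the Drinfeld coproduct \cite{T}. By \cite[\S6.4 and \S7]{RSYZ}, the space $V_v(n)$ is therefore the localized critical cohomology of spiked instantons in the chart at $v$, with its action of the double COHA. In the notation of that paper $\hbar_\mu=-\e_\mu$, and $f_k$ has the opposite sign.

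\subsection{Modifications along curves}

For a face $S$ and sheaves $A,B$ on $S$ put
\[
y_S(A,B)=\sum_{i>j}\chi_S(A_i,B_j)+\sum_{i:\,S_i\ne S}\chi_{S_i\cap S}\big(A_i,B_i(S)\big).
\]
A check in each chart gives
\begin{equation}\label{by}
b(A,B)+y_S(A,B)+y_S(B,A)^\vee=\chi_S(A,B).
\end{equation}

\begin{defn}\rm
Suppose that $F'\subset F$ and that $N=F/F'$ is an $\OO_S$-module. Put
\[
E_S(F',F)=(-1)^{\ell(N)}\eu\big(b(N,F)+y_S(N,N)\big),
\]
where $\ell(N)$ is the total length of those $N_i$ which have finite length and $S_i\ne S$. For all other pairs put $E_S(F',F)=0$. If $\alpha=(C,i)$ and $C\subset S$, the \emph{Hecke series} is
\[
E_{S,\alpha}(z)|F\rangle=\sum_{F'}z^{\chi(F/F')}E_S(F',F)\,|F'\rangle .
\]
Here $F/F'$ is supported on $C$, and the flux of $F'$ is that of $F$ minus $\alpha$.
\end{defn}

The quotients $F/F'$ may have torsion on any sheet through the ends of $C$. For a single box and $S=\{x_1=0\}$ the definition gives $E_S(F-x,F)=-\e_1\langle F-x|e_0|F\rangle$.

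\begin{exa}\rm
Let $D=rS$. By (\ref{by}), up to signs and a rescaling of the basis, $E_S(F',F)$ equals $\eu(\chi_S(F,F)-\chi_S(F',F))$. This is the localization formula for the Ext operator of \cite{CO} at zero mass.
\end{exa}

The next lemma shows that the Hecke operators compose with the kernel $\eu(-\chi_S)$. This is the kernel of the Hall product of the surface $S$, which is the dimensional reduction of $X$ near $S$.

\begin{lmm}\label{prod}
Let $F''\subset F'\subset F$, and put $N'=F'/F''$, $N''=F/F'$. Assume that $F/F''$ is an $\OO_S$-module. Assume also that, for each $i$ with $S_i\ne S$, one of $N'_i,N''_i$ has finite length. Then
\[
E_S(F'',F')E_S(F',F)=(-1)^{\sum_{i>j}[N''_i]\cdot[N'_j]}\,E_S(F'',F)\eu(-\chi_S(N',N'')),
\]
where curve classes are intersected in $S$. If $N'$ or $N''$ has finite length, then $\chi_S(N',N'')$ has no trivial weight.
\end{lmm}

{\it Proof.} The characters of the two Hecke factors on the left add up to that of $E_S(F'',F)$ minus $b(N',N'')+y_S(N',N'')+y_S(N'',N')$. By (\ref{by}) it remains to dualize the last term.

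Locally $S=\{x_1=0\}$ and $x_1F\subset F''$. So no box of $N'$ is a multiple of $x_1$ times a box of $N''$, and $y_S(N'',N')$ has no trivial weight. The rank of its first sum gives the sign in the statement. In the second sum a sheet contributes only if exactly one of $N'_i,N''_i$ has finite length. It then contributes plus or minus this length, which matches the change in $\ell$.

A trivial weight in the last assertion would come from boxes $y\in N'$ and $y'\in N''$ with $y'-y\in\{0,\e_2,\e_3,-\e_1\}$. They lie on the same sheet. Either $y'$ is a multiple of $y$, or $y$ is a multiple of $x_1y'$. Both are impossible. $\blacksquare$

\medskip
In particular, write $N=F/F'$. As long as the enlarged quotient is an $\OO_S$-module,
\begin{align}
E_S(F'-x,F)&=-\e_1\langle F'-x|e_0|F'\rangle\,R_N(x)\,E_S(F',F),\label{a}\\
E_S(F',F+x)&=-\e_1\langle F|e_0|F+x\rangle\,R_N(x+\e_1)\,E_S(F',F),\label{b}
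\end{align}
and the values of $R_N$ here are finite and nonzero.

\begin{lmm}\label{pure}
Let $N=F/F'$ be a line bundle on the edge $C=S\cap S'$. Then
\[
E_S(F',F)\,E_{S'}(F',F)\,\nu(F')/\nu(F)=\eu(-\chi_X(F,N)).
\]
\end{lmm}

{\it Proof.} Let $N$ lie on the sheet $i$. The sum $y_S(N,N)+y_{S'}(N,N)$ is the Euler characteristic of the normal bundle of $C$ in $S_i$, so it equals $1-b(N,N)$. The left hand side is therefore $(-1)^{\rk b(N,F)}\eu(b(N,F)-b(F,N))$.

It remains to see that $\chi_{S_i}(N,F_i)$ has no trivial weight. Let $x_3$ be the coordinate on $C$, and let $x_2$ be the other coordinate on $S_i$. The weights of $\chi_{S_i}(N,F_i^{**})$ lie in $-\e_2+\Z\e_3$. A box $y$ of $F_i^{**}/F_i$ contributes $e^{y-s}(1-q_2^{-1})$, where $s$ is the generator of $N$. Since $s$ and $s+\e_2$ belong to $F_i$, these weights are nontrivial. $\blacksquare$

\section{Reminder on the corner algebra and main result}\label{result}

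\subsection{Reminder on the corner algebra}

Fix a vertex $v$. For each sheet through $v$ take a free boson with
\[
[J^i_m,J^j_n]=\kappa_i\,m\,\delta_{ij}\delta_{m+n,0},\qquad \kappa_i=-\e_{(i)}/\sigma .
\]
Put $J=\sum J^i$ and $\kappa=\sum\kappa_i=-D_v/\sigma$. Let $s_i$ be the weight of the generator of $F_i^{**}$ at $v$; it depends only on the flux. Let $H$ multiply $|F\rangle$ by the sum of the weights of the boxes of $F^{**}/F$ at $v$. Then $e_{k+1}=[H,e_k]$.

We use the free field realization of \cite[\S\S8.2, 8.3, 10.1]{RSYZ}, which is due to \cite{MO,SV} when all sheets lie on one face. In our normalization it reads as follows.

\begin{thm}\label{free}
There is an isomorphism of $V_v(n)$ with the Fock space of the bosons $J^i$ under which $e_0=J_{-1}$, $f_0=J_1$ and
\begin{align*}
H={}&\sum_i\frac1{2\kappa_i^2}\sum_{k,l>0}\big(J^i_{-k}J^i_{-l}J^i_{k+l}+J^i_{-k-l}J^i_kJ^i_l\big)\\
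&+\sum_i\sum_{k>0}\Big(\frac{\sigma(k-1)}2+\frac{s_i}{\kappa_i}\Big)J^i_{-k}J^i_k+\sigma\sum_{i<j}\sum_{k>0}kJ^i_{-k}J^j_k .
\end{align*}
\end{thm}

Put $\rho_i=\frac\sigma2\sum_j\sgn(i-j)\kappa_j$ and $6B_i=\rho_i^2+\frac\sigma2\sum_j\sgn(i-j)\rho_j\kappa_j$. Define the normally ordered fields
\begin{align*}
T&=\sum_i\Big(\frac{(J^i)^2}{2\kappa_i}-\rho_i\partial J^i\Big),\\
W&=\sum_i\Big(\frac{(J^i)^3}{6\kappa_i^2}-\frac{\rho_i}{2\kappa_i}J^i\partial J^i+B_i\partial^2J^i\Big)+\frac\sigma4\sum_{i<j}\big(\partial J^i\,J^j-J^i\partial J^j\big).
\end{align*}
We call $J,T,W$ the \emph{currents} at $v$. They generate a vertex algebra $\W_v$ over $\Bbbk$. This is the corner algebra in its Miura form \cite{PR2}, through which the COHA acts in \cite{RSYZ}.

By Wick's theorem, $T$ is a Virasoro field of central charge
\begin{equation}\label{cc}
\big(D_v^3+(\e_1\e_2+\e_2\e_3+\e_3\e_1)D_v\big)/\sigma ,
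\end{equation}
the field $J$ is primary, and $J_1W=T$, $L_1W=0$, $L_2W\in\Bbbk J$. Hence, for some constant $c'$,
\begin{equation}\label{rel}
[W_m,J_n]=-nL_{m+n},\qquad[L_m,W_n]=(2m-n)W_{m+n}+c'(m^3-m)J_{m+n}.
\end{equation}

Let $J^i_0$ act by $\kappa_i(s_i+\e_{(i)}/2-\rho_i)$. Then Theorem \ref{free} becomes
\begin{equation}\label{H}
H=W_0+\frac\sigma2\sum_{k>0}kJ_{-k}J_k+{\rm const},
\end{equation}
with a constant depending on the flux. The operator $L_0$ acts by the number of boxes of $F^{**}/F$ at $v$ plus
\begin{equation}\label{L0}
\frac12\sum_i\kappa_i\big((s_i+\e_{(i)}/2)^2-\rho_i^2\big).
\end{equation}
From (\ref{H}) we get $e_1=L_{-1}+\frac{\sigma\kappa}2J_{-1}$ and $f_1=L_1+\frac{\sigma\kappa}2J_1$. Thus $L_{-1}^\dagger=L_1$, and by induction $J_n^\dagger=J_{-n}$. Now (\ref{H}) and (\ref{rel}) give $L_n^\dagger=L_{-n}$ and $W_n^\dagger=W_{-n}$.

\subsection{The gluing fields}

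Let $C\subset S$, and let $\e_{S,v}$ be the weight of the equation of $S$ at $v$. Put
\[
G_S(z)=\prod_{v\in C}\exp\Big(-\e_{S,v}\sum_{k>0}\frac{z^k}kJ^v_{-k}\Big),\qquad\Phi_{S,\alpha}(z)=G_S(z)^{-1}E_{S,\alpha}(z).
\]
As for lattice vertex algebras, we need a sign cocycle. Choose a bimultiplicative map $\epsilon:\Lambda\times\Lambda\to\{\pm1\}$ with
\begin{equation}\label{coc}
\epsilon(\alpha,\beta)\epsilon(\beta,\alpha)=(-1)^{p_Cp_{C'}+\delta_{ij}C\cdot C'},\qquad\alpha=(C,i),\ \beta=(C',j).
\end{equation}
The intersection is taken in $S_i$. Such a map exists because the right hand side is $1$ for $\alpha=\beta$. Let $\epsilon_\alpha$ act by $\epsilon(\alpha,n)$ in flux $n$.

\begin{defn}\rm
For each edge $C\subset D$ order the two faces $S,S'$ containing it, and put
\[
\Phi_C^+(z)=\sum_{\alpha=(C,i)}\Phi_{S,\alpha}(z)\epsilon_\alpha,\qquad
\Phi_C^-(z)=\sum_{\alpha=(C,i)}\big(\Phi_{S',\alpha}(1/z)\epsilon_\alpha\big)^\dagger .
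\]
The \emph{gluing fields} are $\phi^\pm_C(z)=z^{-h_C}\Phi^\pm_C(z)$, where $h_C=1+\frac12D\cdot C$.
\end{defn}

We give flux $n$ the parity $\sum p_Cn_{C,i}$, so that $\phi_C^\pm$ has parity $p_C$.

\subsection{Main result}

\begin{thm}\label{main}
Let $X$ be a smooth toric Calabi--Yau $3$-fold and $D$ an effective toric divisor.
\begin{enumerate}
\item The currents at all vertices and the gluing fields of all edges are mutually local. They generate a vertex superalgebra $\W_{X,D}$ over $\Bbbk$. The space $V_{X,D}$ is a module over it, twisted by the involution $(-1)^{2L_0}$. It is untwisted if all the numbers $D\cdot C$ are even.
\item The algebra $\W_{X,D}$ is a conformal extension of $\bigotimes_v\W_v$. Its central charge is the equivariant integral $\int_X(D^3+c_2(X)D)$. The field $\phi_C^\pm$ has conformal weight $h_C$ and commutes with $\W_v$ for $v\notin C$. If $v\in C$ and $\e$ is the weight of the coordinate on $C$ at $v$, then $\phi^\pm_C$ is a highest weight vector for $\W_v$, of charge $\mp1/\e$ and weight $\frac12(1+D_v/\e)$.
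\item The Hecke operators $e_k$, $f_k$, $G_S(z)\Phi_C^+(z)$ and $\Phi_C^-(z)G_{S'}(1/z)^\dagger$ act through the completed algebra of modes of $\W_{X,D}$. The module $V_{X,D}$ is irreducible over $\K$.
\item The algebra $\W_{X,D}$ does not depend on the $\mathcal L_i$. It does not depend on the framing parameters either: $\W_{X,D}\otimes_\Bbbk\K$ acts faithfully on $V_{X,D}$.
\end{enumerate}
\end{thm}

The proof has four steps.

Step 1. The residue theorem gives the commutators of a Hecke series with $e_k$ and $f_k$. These imply that the gluing fields are local with respect to the currents (\S\ref{currents}). After this, any relation between gluing fields can be tested on primary sheaves.

Step 2. Between a primary covector and any vector, a product of two raising fields is a sum over line bundles on ${\bf P}^1$. We evaluate it by residues (\S\ref{pp}).

Step 3. A product of a raising and a lowering field is a multiple hypergeometric series. The Euler transformation compares the two orders of multiplication (\S\ref{pm}).

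Step 4. We prove irreducibility, and we obtain part 4 by enlarging $X$ (\S\ref{end}).

\section{Gluing fields and currents}\label{currents}

In this section $v$ is an end of $C$, the face $S$ is $\{x_1=0\}$, and $x_3$ is the coordinate on $C$. We write $E=E_{S,\alpha}(z)$ and $E(F',F)=E_S(F',F)$.

\subsection{Ward identities}\label{ward}

For a polynomial $p=\sum p_ku^k$ put $e[p]=\sum p_ke_k$ and $f[p]=\sum p_kf_k$. Let $E\{g\}$ be obtained from $E$ by multiplying each matrix element by a function $g$ of the pair $F'\subset F$. As before $N=F/F'$.

\begin{prp}\label{wardp}
We have
\begin{align}
e[p]\,E-E\,e[p(u+\e_1)]&=\frac1{z\e_2\e_3}\,E\Big\{\oint p/R_N\Big\},\label{w1}\\
f[p]\,E-E\,f[p]&=-\frac z{\e_2\e_3}\,E\Big\{\oint p\,\psi_{F'}R_N\Big\}.\label{w2}
\end{align}
\end{prp}

{\it Proof.} We compare matrix elements between $\langle F'|$ and $|F\rangle$. We may assume that away from $v$ the pair satisfies the conditions in the definition of $E$.

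Consider (\ref{w1}). Both sides vanish unless $F'\subset F$. Suppose first that $x_1N=0$. The character $N_v(1-q_2^{-1})(1-q_3^{-1})$ is that of the Koszul complex of $N$ on $S$. Hence $1/R_N$ can have poles only at the socle boxes $x$ of $N$, and at the points $x+\e_1$ where $x$ is a generator of $N$. Write $R_N=R_xR_{N-x}$. By (\ref{R}), (\ref{a}) and (\ref{b}), these poles are simple, and in the two cases
\begin{align*}
\langle F'|e_0|F'+x\rangle E(F'+x,F)&=(\e_2\e_3)^{-1}E(F',F)\Res_x(1/R_N),\\
E(F',F-x)\langle F-x|e_0|F\rangle&=-(\e_2\e_3)^{-1}E(F',F)\Res_{x+\e_1}(1/R_N).
\end{align*}
Summing over $x$ gives (\ref{w1}).

Suppose now that $x_1N\ne0$. The right hand side is zero. The left hand side has a nonzero term only if $N$ contains exactly one pair of boxes $x$ and $x'=x_1x$. In that case $x$ is a generator and $x'$ is a socle box, and there are two terms. By (\ref{a}) and (\ref{b}), each of them equals
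\[
-\e_1\,p(x')\,\langle F'|e_0|F'+x'\rangle\,\langle F-x|e_0|F\rangle\,R_{N-x-x'}(x')\,E(F'+x',F-x),
\]
so they cancel.

Consider (\ref{w2}). If $F'\not\subset F$, there are nonzero terms only if $F'\setminus F$ is a single box $x$. Let $N_0=F/(F'-x)$. Then $E(F',F+x)=E(F'-x,F)\eu b(N_0,x)$. By (\ref{ef}) the two matrix elements of $f_0$ have the inverse ratio, so the two terms cancel. If $F'\subset F$ and $x_1N\ne0$, all terms vanish.

Finally let $x_1N=0$, and put $\Theta(u)=\psi_{F'}(u)R_N(u)=\psi_F(u)R_N(u+\e_1)$. The left hand side is a sum over the boxes $x$ which can be removed from $F'$, or added to $F$, so that the quotient remains an $\OO_S$-module. By (\ref{res}), (\ref{a}) and (\ref{b}), such a box contributes $-(\e_2\e_3)^{-1}E(F',F)\Res_x(p\Theta)$.

It remains to show that $\Theta$ has no other poles. Its poles are the weights with negative coefficient in
\[
Y=F_v(1-q_2^{-1})(1-q_3^{-1})-F'_v(1-q_2)(1-q_3).
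\]
On a sheet with $S_i=S$, such a weight is a box which can be added to $F$, or a generator of $F'$. On a sheet $\{x_2=0\}$ we have
\[
Y=(q_3-1)(F'/x_1F)_v+(q_3^{-1}-1)(x_1^{-1}F'/F)_v .
\]
So the poles are generators of $F'/x_1F$ or socle boxes of $x_1^{-1}F'/F$, and these are among the boxes in our sum. The sheets $\{x_3=0\}$ are treated in the same way. $\blacksquare$

\subsection{Locality with respect to the currents}

\begin{prp}\label{loc}
Let $\Phi=\Phi_{S,\alpha}(z)$, $c=-1/\e_3$ and $h_v=\frac12(1+D_v/\e_3)$. For the currents at $v$ and all $n\in\Z$,
\[
[J_n,\Phi]=cz^n\Phi,\qquad[L_n,\Phi]=z^n\big([L_0,\Phi]+nh_v\Phi\big).
\]
The operator $z^{-n}[W_n,\Phi]$ is a polynomial in $n$ of degree at most $2$, and its coefficient of $n^2$ is proportional to $\Phi$. Moreover $\sum_v[L_0^v,\Phi]=z\partial_z\Phi$.
\end{prp}

The proof is given in Appendix \ref{app}. It follows that $\Phi_{S,\alpha}(z)$ and $\Phi_{S,\alpha}(1/z)^\dagger$ are fields, and that they are local with respect to all currents.

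\subsection{Reduction to primary sheaves}

The first lemma is a form of Goddard's uniqueness argument.

\begin{lmm}\label{uniq}
Let $\mathcal B(z,w)$ be a formal distribution with coefficients in ${\rm End}\,V$. Suppose that for each current $a$ and some $l$ we have $(x-z)^l(x-w)^l[a(x),\mathcal B]=0$. If $\mathcal B|F\rangle=0$ for all primary $F$, or if $\langle F|\mathcal B=0$ for all primary $F$, then $\mathcal B=0$.
\end{lmm}

{\it Proof.} If $\mathcal B\xi=0$, then $(x-z)^l(x-w)^l\mathcal B\,a(x)\xi=0$. Since $a(x)\xi$ is a Laurent series in $x$, induction on the power of $x$ gives $\mathcal B\,a(x)\xi=0$. So the kernel of $\mathcal B$ is stable under the currents, and hence under the $e_k$. These operators generate $V$ from the primary vectors. For covectors take adjoints. $\blacksquare$

\begin{cor}\label{indep}
If $C=S\cap S'$, then $\Phi_{S',\alpha}$ is a nonzero constant multiple of $\Phi_{S,\alpha}$.
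\end{cor}

{\it Proof.} Let $F'$ be primary. Then $\langle F'|\Phi_{S,\alpha}=\langle F'|E_{S,\alpha}$. The quotients $N=F/F'$ have no zero-dimensional subsheaves, so they are line bundles on $C$. For these $y_S(N,N)$ depends only on $S$ and $\alpha$. Apply Lemma \ref{uniq}. $\blacksquare$

\medskip
Let $N_{u,k}$ be the line bundle of degree $k$ on $C$ with weight $u$ at $v$. Its weight at the other end is $u+k\e_3$.

\begin{lmm}\label{poly}
Let $Y_k$ be $-\chi_S(N_{u,k},A)$ or $\chi_S(A,N_{u,k})-\chi_X(F,N_{u,k})$, where $A$ is a sheaf on $S$ of dimension $\le1$ and $F$ is a fixed sheaf. Let $d=\rk Y_k$, which is independent of $k$. Then $\oint\eu Y_k$ is a polynomial in $k$ of degree at most $d+1$. Consequently $\sum_{k\in\Z}(z/w)^k\oint\eu Y_k$ is killed by $(z-w)^{\max(d+2,0)}$.
\end{lmm}

{\it Proof.} We have $Y_k=e^{\pm u}(Y+e^{\pm k\e_3}Y')$, where $Y,Y'$ are the contributions of the two ends. Expand them in homogeneous rational functions of the weights. The expansions have no terms of negative degree. So the $j$-th power sum $\pi_j$ of the zeros and poles of $\eu Y_k$, counted with signs, is a polynomial in $k$ of degree at most $j$. Now use $\eu Y_k=\pm u^d\exp(-\sum_j\pi_j/ju^j)$. $\blacksquare$

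\section{Two raising fields}\label{pp}

We prove that $\Phi_C^+$ and $\Phi^+_{C'}$ are mutually local. The same statement for $\Phi^-$ follows by taking adjoints.

Let $\alpha=(C,i)$ and $\beta=(C',j)$. If $C$ and $C'$ are disjoint, the two Hecke series and their exponential factors commute, and (\ref{coc}) gives the required sign. Otherwise let $S$ contain both edges, and write $\Phi_\alpha=\Phi_{S,\alpha}$, $E_\alpha=E_{S,\alpha}$.

By Lemma \ref{uniq} it is enough to consider matrix elements between $\langle F''|$ and $|F\rangle$ with $F''$ primary, and to bound the order of locality uniformly. In this case $N=F/F''$ has no zero-dimensional subsheaves. Moving $G_S(w)$ to the left by Proposition \ref{loc} gives
\begin{equation}\label{undress}
\langle F''|\Phi_\alpha(z)\Phi_\beta(w)=\prod_{v\in C\cap C'}(1-w/z)^{-\e_1/\e_3}\ \langle F''|E_\alpha(z)E_\beta(w).
\end{equation}
Here $S=\{x_1=0\}$ at each common vertex, and $x_3$ is the coordinate on $C$.

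\subsection{Adjacent edges}

Let $C\ne C'$ meet at $v$. By Corollary \ref{indep} we may use their common face for both fields. At $v$ the boxes of $N$ form a ray $[s)$ in the direction $x_3$ and a ray starting at some $s'$ in the direction $x_2$. Either $N$ is the direct sum of the two rays, or $i=j$ and $N$ is generated by one box. In the latter case we take $s'=s+\e_2$.

An intermediate sheaf $F'$ is determined by the ray $N'=F'/F''=[s+n\e_3)$ at $v$. Put $\theta=\e_2/\e_3$. By (\ref{R}),
\[
\eu(-\chi_S(N',N/N'))=\frac{(1+\theta)_n}{n!}\,(s'-s-\e_2-n\e_3),
\]
where $(a)_n=a(a+1)\cdots(a+n-1)$. In the non-split case the value $n=0$ is not allowed, but then the expression on the right is zero for $n=0$. So we may sum over all $n\ge0$. By Lemma \ref{prod}, (\ref{undress}) and the binomial theorem, the matrix element of $\Phi_\alpha(z)\Phi_\beta(w)$ is a monomial in $z,w$ times
\[
\pm E_S(F'',F)\Big(s'-s-\frac{\e_2z+\e_3w}{z-w}\Big).
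\]
The sign is minus exactly when $j>i$.

For the opposite order the monomial is the same, and we exchange $(s,\e_3,z,i)$ with $(s',\e_2,w,j)$. The bracket changes sign. Therefore
\[
(z-w)\big(\Phi_\alpha(z)\Phi_\beta(w)-(-1)^{\delta_{ij}}\Phi_\beta(w)\Phi_\alpha(z)\big)=0 .
\]
Together with (\ref{coc}), this is locality with the sign $(-1)^{p_Cp_{C'}}$.

\subsection{The same edge}

Let $C=C'$ have self-intersection $m$ in $S$. The total exponent in (\ref{undress}) is $-S\cdot C=m+2$.

Suppose first that $i\ne j$. Then $N=M_1\oplus M_2$ is a sum of two line bundles on $C$, and $N'=F'/F''$ is a nonzero invariant subsheaf of $M_1$ or of $M_2$. Between these two cases Lemma \ref{prod} has a relative sign $(-1)^m$, which is cancelled by (\ref{coc}). Also $\chi_S(N',N')$ is constant. Hence the matrix element of $\Phi_C^+(z)\Phi_C^+(w)$ is a constant times $(1-w/z)^{m+2}a(z,w)$, where
\[
a(z,w)=\sum_{l=1,2}\ \sum_{N'\subset M_l}z^{\chi(N')}w^{\chi(N)-\chi(N')}\eu(-\chi_S(N',N)).
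\]

We claim that
\begin{equation}\label{swap}
a(w,z)=\sum_{l=1,2}\ \sum_{M\supset M_l}z^{\chi(M)}w^{\chi(N)-\chi(M)}\eu(-\chi_S(N,M)),
\end{equation}
where $M$ runs over equivariant line bundles on $C$. Match $N'\subset M_2$ with the $M\supset M_1$ which has the same colengths at the two ends. For zero colengths the two terms agree. Let $s_1,s_2$ be the generators of $M_1,M_2$ at one end. By (\ref{R}), raising the colength there from $n-1$ to $n$ multiplies both Euler classes by
\[
\frac{(n\e_3+\e_2)(s_2-s_1+n\e_3+\e_2)}{n\e_3\,(s_2-s_1+n\e_3)} .
\]
The same holds with $M_1$ and $M_2$ exchanged. This proves (\ref{swap}).

Now consider $g_k(u)=\eu(-\chi_S(N_{u,k},N))$. By Serre duality,
\[
\chi_S(N_{u,k},M_l)=\chi_C(N_{u,k},M_l)+\chi_C(M_l,N_{u,k}\otimes K_S)^\vee .
\]
So the poles of $g_k$ are simple and of two kinds. If $N'=N_{u,k}\subset M_l$, the residue is $-\eu(-\chi_S(N',N))$. If $M=N_{u,k}\otimes K_S\supset M_l$, the residue is $\eu(-\chi_S(N,M))$, and $k+1=\chi(M)+m+2$. Here we used that the rank $2m$ is even. Summing the residues gives
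\begin{equation}\label{EE}
(z/w)^{m+2}a(w,z)-a(z,w)=w^{\chi(N)}\sum_{k\in\Z}(z/w)^{k+1}\oint g_k .
\end{equation}
By Lemma \ref{poly}, for some $l$ depending only on $m$,
\[
(z-w)^l\big((1-w/z)^{m+2}a(z,w)-(-1)^m(1-z/w)^{m+2}a(w,z)\big)=0 .
\]
This is the required relation.

Suppose now that $i=j$. By Corollary \ref{indep} we may take $S=S_i$. Then $N$ has a subsheaf $M_1$ with quotient $M_2$, both line bundles on $C$, and only the subsheaves $N'\subset M_1$ occur. Multiply $M_2$ by a generic character $e^\tau$, apply (\ref{EE}) to the direct sum, and let $\tau\to0$. The terms of $a$ with $N'\subset M_1$ are regular at $\tau=0$ and give our matrix element.

The terms with $N'\subset M_2$ tend to zero. Indeed, the equation of $C$ in $S$ gives a nonzero equivariant map $M_2\to M_1(C)$. So at $\tau=0$ the character
\[
-\chi_S(N',M_1)=\chi_C(N',M_1(C))-\chi_C(N',M_1)
\]
acquires the trivial weight with multiplicity one. The conclusion follows as before. $\blacksquare$

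\section{A raising and a lowering field}\label{pm}

\subsection{The Euler transformation}

Let $\Xi(u)=\prod_l(u-b_l)\big/\prod_{p\in\mathcal P_+\sqcup\mathcal P_-}(u-p)$ satisfy $\Xi(\infty)=1$, and let $\e\ne0$. Assume that the half-lines $p\pm\Z_{\ge0}\e$, for $p\in\mathcal P_\pm$, are pairwise disjoint. Put
\[
\mathcal Z_+(t)=\sum_{n\in\Z_{\ge0}^{\mathcal P_+}}t^{|n|}\prod_{\{p,p'\}\subset\mathcal P_+}\frac{p-p'+(n_p-n_{p'})\e}{p-p'}
\prod_{p\in\mathcal P_+}\frac{\prod_l\big(\frac{p-b_l}\e\big)_{n_p}}{\prod_{p'\in\mathcal P_+}\big(1+\frac{p-p'}\e\big)_{n_p}\prod_{p'\in\mathcal P_-}\big(\frac{p-p'}\e\big)_{n_p}} .
\]
Define $\mathcal Z_-$ by exchanging $\mathcal P_+$ with $\mathcal P_-$ and replacing $\e$ by $-\e$. The following is the termwise limit $q\to1$ of Kajihara's Euler transformation.

\begin{thm}[\cite{Ka}]\label{kaj}
$\mathcal Z_+(t)=(1-t)^{-\gamma}\mathcal Z_-(t)$, where $\gamma=\e^{-1}\oint\Xi$.
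\end{thm}

We use it in a recursive form. For a finite set $\Gamma$ put
\[
\Xi_\Gamma(u)=\Xi(u)\prod_{y\in\Gamma}\frac{(u-y)^2}{(u-y)^2-\e^2}.
\]
Identify the index $n$ in $\mathcal Z_\pm$ with the union $\Gamma$ of the initial segments of lengths $n_p$ of the half-lines. Adding one more point $x$ to $\Gamma$ multiplies the term by
\begin{equation}\label{rule}
\pm\,t\,\e^{-1}\Res_x\Xi_\Gamma .
\end{equation}

\subsection{Intermediate sheaves}

Let $\alpha=(C,i)$ and $\beta=(C',j)$, and let $S\supset C$, $S'\supset C'$ be \emph{distinct} faces. For $C=C'$ this is the choice made in the definition of $\Phi_C^\pm$. For $C\ne C'$ it is allowed by Corollary \ref{indep}. Put
\[
E^+=E_{S,\alpha}(z),\quad E^-=E_{S',\beta}(1/w)^\dagger,\quad G=G_S(z),\quad G'=G_{S'}(1/w)^\dagger,\quad t=z/w,
\]
and write $E^+=G\Phi^+$, $E^-=\Phi^-G'$.

At a common vertex $v$ of $C$ and $C'$ number the coordinates so that $S=\{x_1=0\}$ and $S'=\{x_2=0\}$. Let $x_d$ and $x_{d'}$ be the coordinates on $C$ and $C'$. Commuting the exponentials by Proposition \ref{loc}, we get
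\begin{equation}\label{dress}
E^-E^+=\prod_{v\in C\cap C'}(1-t)^{-\gamma_v}\ G\,\Phi^-\Phi^+G',\qquad E^+E^-=G\,\Phi^+\Phi^-G',
\end{equation}
where $\gamma_v=\e_1\e_2\kappa+\e_2/\e_d+\e_1/\e_{d'}$.

Consider matrix elements between $\langle F''|$ and $|F\rangle$. Put
\[
P=F\cap F'',\qquad U=F+F'',\qquad A=F/P=U/F'',\qquad B=F''/P=U/F .
\]
The matrix element of $E^-E^+$ is a sum over \emph{lower} sheaves $F'\subset P$, and that of $E^+E^-$ is a sum over \emph{upper} sheaves $F'\supset U$. Both vanish unless $A$ is an $\OO_S$-module supported on $C$, and $B$ is an $\OO_{S'}$-module supported on $C'$. We assume this.

At a common vertex the lower sheaves must contain $P_0$ and the upper sheaves must lie in $U_0$, where
\[
P_0=x_1F+x_2F'',\qquad U_0=\{\xi:\ x_1\xi\in F'',\ x_2\xi\in F\}.
\]
Here $\xi$ runs over the Laurent monomials on the sheets. The modules $Q_+=P/P_0$ and $Q_-=U_0/U$ are killed by $x_1$ and $x_2$. So they split into \emph{strings} of boxes connected by $x_3$. Put
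\[
\Xi=\psi_P\,R^S_A\,R^{S'}_B,\qquad\e=\e_3 .
\]

\begin{lmm}\label{strings}
\leavevmode
\begin{enumerate}
\item Removing a box $x$ from a lower sheaf $F'$ multiplies its term by $t\e_3^{-1}\Res_x\Xi_{P/F'}$. Adding a box $x$ to an upper sheaf multiplies its term by $-t\e_3^{-1}\Res_x\Xi_{F'/U}$. Here the new sheaf is assumed to be lower, respectively upper, and a ray $[s)$ contributes the factor $(u-s)/(u-s+\e_3)$ to $\Xi_\Gamma$.
\item The poles of $\Xi$ are simple. They form the set $\mathcal P_+$ of first boxes of the strings of $Q_+$ and the set $\mathcal P_-$ of last boxes of the finite strings of $Q_-$. The corresponding half-lines are disjoint. The zeros of $\Xi$ are the points just after the finite strings of $Q_+$ and just before the strings of $Q_-$.
\end{enumerate}
\end{lmm}

{\it Proof.} 1. Apply (\ref{a}), respectively (\ref{b}), to both factors, and use (\ref{res}). The functions which appear are
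\[
\psi_{F'}(u)R^S_{F/F'}(u)R^{S'}_{F''/F'}(u)\qquad\text{and}\qquad\psi_{F'}(u)R^S_{F'/F''}(u+\e_1)R^{S'}_{F'/F}(u+\e_2).
\]
The first equals $\Xi$ for $F'=P$, and the second equals $\Xi$ for $F'=U$. By (\ref{R}), a further box or ray multiplies them by the stated factor.

2. The divisor of $\Xi$ has the character
\[
Y=(1-q_3)(q_1F_v+q_2F''_v-P_v)+(1-q_3^{-1})U_v .
\]
On each sheet we have $q_1F_v+q_2F''_v=(P_0)_v+q_3^{-1}(U_0)_v$. On $\{x_1=0\}$ this holds because $P_0=x_2F''$ and $U_0=x_2^{-1}F$, and the case $\{x_2=0\}$ is symmetric. On $\{x_3=0\}$ it is inclusion--exclusion for $x_1F$ and $x_2F''$, whose intersection is $x_1x_2U_0$. Therefore
\[
Y=(q_3-1)(Q_+)_v+(q_3^{-1}-1)(Q_-)_v .
\]

It remains to exclude overlaps. On a sheet containing the $x_3$-axis, a coset of $\Z\e_3$ contains at most one string of $Q_+$ and one of $Q_-$. The string of $Q_-$ comes first, because it is disjoint from $U$.

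On a sheet $\{x_3=0\}$ the strings are single boxes, and two boxes in one coset differ by a power of $x_1x_2$. They cannot both lie in $Q_+$, or both in $Q_-$. Nor can one lie in each, because $x_1x_2U_0\subset P_0$. $\blacksquare$

\medskip
Thus the nonzero terms of $\mathcal Z_+$ correspond to the quotients of $Q_+$ of finite length. Those of $\mathcal Z_-$ correspond to the submodules of $Q_-$ of finite length.

\subsection{The case $\alpha\ne\beta$}

Here $P$ is a lower sheaf and $U$ is an upper sheaf. All the others differ from them by finitely many boxes at the common vertices. By Lemma \ref{strings}, the two matrix elements are the term of $P$ times $\prod_v\mathcal Z_+$, and the term of $U$ times $\prod_v\mathcal Z_-$.

Passing from $P$ to $U$ multiplies the matrix element of $E^+$ by $\eu b(A,B)$. By (\ref{nu}), it multiplies that of $E^-$ by $(-1)^{\rk b(B,A)}\eu(-b(A,B))$. We have $\rk b(B,A)=-\delta_{ij}C\cdot C'$.

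Since $\psi_P=1+\sigma\kappa/u+\cdots$, formula (\ref{R}) gives $\e_3^{-1}\oint\Xi=\gamma_v$. So the factor in Theorem \ref{kaj} is exactly the factor in (\ref{dress}). We obtain
\[
\Phi^-\Phi^+=(-1)^{\delta_{ij}C\cdot C'}\,\Phi^+\Phi^- .
\]
By (\ref{coc}), these components of $\Phi_{C'}^-$ and $\Phi^+_C$ supercommute.

\subsection{The case $\alpha=\beta$}

It remains to treat the part of $[\Phi_C^-(w),\Phi_C^+(z)]$ which preserves the flux. Now we sum over all sheets $i$ containing $C=S\cap S'$, and the cocycle cancels. By Lemma \ref{uniq} we may assume that $F$ is primary. Then $P=F''\subset F=U$, the sheaf $A$ has finite length, and $B=0$. Put
\[
g_k(u)=\eu\big(\chi_S(A,N_{u,k})-\chi_X(F,N_{u,k})\big)=\eu\big(\chi_S(N_{u,k},A)-\chi_X(P,N_{u,k})\big).
\]

\begin{prp}\label{diag}
The supercommutator satisfies
\[
\langle P|\,G\,[\Phi_C^-(w),\Phi_C^+(z)]\,|F\rangle=z^{\chi(A)}E_S(P,F)\sum_{k\in\Z}t^{k+1}\oint g_k .
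\]
\end{prp}

{\it Proof.} We first find the poles of $g_k$. For a sheet containing $C$, Serre duality gives
\[
\chi_X(F_i,N_{u,k})=\chi_C(F_i|_C,N_{u,k})+\chi_C(N_{u,k},F_i(C)|_C)^\vee .
\]
A box $y\in A$ at $v$ contributes a pole at $y+\e_3$ and a zero at $y+\e_2+\e_3$. So the pole of $y$ is cancelled if $y-\e_2\in A$. On a sheet $\{x_3=0\}$ only the pole of the corner box survives. It is cancelled by the zero coming from $-\chi_X(F_i,N_{u,k})$. On a sheet containing $C$ only the poles of the boxes on the $x_3$-axis survive. The same applies at the other end.

Let $\ell,\ell'$ be the numbers of these boxes on the sheet $i$ at the two ends. Suppose that the generators of $N_{u,k}$ lie $l$ and $l'$ steps above those of $F_i|_C$. Then the order of the pole is $[l\le\ell]+[l'\le\ell']-1$, where a bracket is $1$ if the inequality holds and $0$ otherwise. Let $M_i$ be the quotient of $P_i|_C$ by its torsion. We conclude that the poles of $g_k$ are simple and of two kinds:
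\begin{itemize}
\item[(i)] $N_{u,k}\supset M_i$;
\item[(ii)] $N_{u,k}\subset F_i(C)|_C$, and the corresponding sheaf $F'\supset F$ is such that $F'/P$ is an $\OO_S$-module.
\end{itemize}
The last condition fails exactly when a box of $A$ contributes a zero which cancels the pole.

The upper sheaves correspond to the poles (ii). Let $N=F'/F$. By Lemmas \ref{prod} and \ref{pure}, the term of $F'$ is
\[
z^{\chi(A)}t^{\chi(N)}E_S(P,F)\eu\big(\chi_S(A,N)-\chi_X(F',N)\big).
\]
Since $\eu\chi_X(N,N)=(-1)^{p_C+1}$, the last factor is $-(-1)^{p_C}$ times the residue of $g_k$. So the poles (ii) account for the term $-(-1)^{p_C}\Phi_C^+\Phi_C^-$ of the supercommutator.

For each $i$ there is a largest lower sheaf, namely the kernel of $P\to M_i$. By the same two lemmas, its term is $z^{\chi(A)}t^{\chi(M_i)}E_S(P,F)$ times the residue of $g_k$ at $N_{u,k}=M_i$. At either end, $M_i$ is an infinite string $[s)$ of $Q_+$. The other lower sheaves arise by removing initial segments of the remaining strings. By Lemma \ref{strings}, they contribute the series $\mathcal Z_+$ of the function
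\[
\Xi_{[s)}(u)=\Xi(u)\,\frac{u-s}{u-s+\e_3}.
\]

As $F$ is primary, $Q_-$ has no finite strings, and it has no string in the coset $s+\Z\e_3$. Hence for this function $\mathcal P_-=\{s-\e_3\}$. Again $\gamma=\gamma_v$. By (\ref{rule}), Theorem \ref{kaj} reads
\[
\mathcal Z_+=(1-t)^{-\gamma_v}\sum_{n\ge0}t^n\prod_{l=1}^n\Xi(s-l\e_3).
\]
On the other hand, the second formula for $g_k$ shows that adding a box $x$ to $N_{u,k}$ multiplies the residue by $\psi_P(x)R^S_A(x)=\Xi(x)$. So the two sums, one for each end, run through the residues at the poles (i). By (\ref{dress}), these account for the term $\Phi_C^-\Phi_C^+$. $\blacksquare$

\medskip
The character defining $g_k$ has rank $D\cdot C$. Lemmas \ref{poly} and \ref{uniq} now give
\[
(z-w)^{\max(D\cdot C+2,\,0)}\,[\Phi^-_C(w),\Phi^+_C(z)]=0 .
\]

\section{The vertex algebra $\W_{X,D}$}\label{end}

\subsection{Proof of Theorem \ref{main}}

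1. Mutual locality was proved in \S\S\ref{currents}--\ref{pm}. The exponents of $\phi^\pm_C$ lie in $h_C+\Z\subset\frac12\Z$. By Li's theorem \cite{Li}, mutually local twisted fields generate a vertex superalgebra under the $n$-th products, and the space on which they act is a twisted module over it.

2. Free boson algebras are simple, so $\bigotimes_v\W_v$ acts faithfully. By localization on $C$,
\[
\sum_{v\in C}h_v=1+\tfrac12D\cdot C=h_C .
\]
For $L_n=\sum_vL^v_n$, Proposition \ref{loc} and its adjoint give
\[
[L_n,\phi_C^\pm(z)]=z^n\big(z\partial_z+(n+1)h_C\big)\phi_C^\pm(z).
\]
Hence $\sum_vT^v$ is a conformal vector. The sum of (\ref{cc}) over the vertices is the localization formula for $\int_X(D^3+c_2(X)D)$. The remaining assertions restate Proposition \ref{loc}.

3. The first assertion follows from (\ref{H}), from $e_{k+1}=[H,e_k]$ and its adjoint, and from the definitions. The functions $\psi_F$ at all the vertices determine $F$. So the operators $[f_0,e_k]$ have simple joint spectrum, and every submodule is spanned by basis vectors. The operators $e_0,f_0$ connect all fixed sheaves of one flux. The fields $\Phi_C^\pm$ have nonzero matrix elements between primary sheaves whose fluxes differ by $(C,i)$. Hence $V$ is irreducible.

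4. Extend the triangles of $X$ to a unimodular triangulation of a convex polygon containing them in its interior. This gives an open embedding $X\subset X'$ in which every toric curve of $X$ has compact closure. Let $D'$ be the closure of $D$, extend the $\mathcal L_i$ and the cocycle, and put $V'=V_{X',D'}$.

Consider on $V'$ only the fields attached to the vertices and edges of $X$. Their matrix elements are computed in the charts of $X$. By (\ref{V}), $V'$ is a direct sum of copies of modules $V_{X,D}$ built from various tuples of equivariant line bundles, and every tuple occurs. The cocycle may change by a sign character of $\Lambda$, which is removed by rescaling the basis.

Take a $\K$-linear combination of iterated products of these fields. It is local with respect to all of $\W_{X',D'}$. By the argument of Lemma \ref{uniq}, its kernel is a submodule of the irreducible module $V'$. So it vanishes on one summand if and only if it vanishes on all of them. The $\K$-linear relations among iterated products are therefore independent of the $\mathcal L_i$.

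Twisting $\mathcal L_i$ by a character $\lambda$ of $\bf T$ applies the automorphism $a_i\mapsto a_i+\lambda$ of $\K$ to all matrix elements. So the space of relations among any finite set of iterated products is stable under these automorphisms. Its reduced echelon basis is then defined over their fixed field, which is $\Bbbk$. This means that $\W_{X,D}\otimes_\Bbbk\K$ acts faithfully. $\blacksquare$

\subsection{Examples}

\begin{exa}\rm
Let $X=T^*{\bf P}^1\times\C$ and $D=r\,T^*{\bf P}^1$. The gluing fields are even of weight $1$. For $P=F$, the polynomial $\oint g_k$ in Proposition \ref{diag} has leading term $-r\e_1k$, where $\e_1$ is the weight of the coordinate on $\C$. This is $r$ times its value in rank one, as expected of currents of $\widehat{\mathfrak{sl}(2)}$ at level $r$.
\end{exa}

\begin{exa}\rm
On the resolved conifold the gluing fields are odd. If $D\cdot C=1$ they have weight $3/2$, in agreement with the supercurrents predicted in \cite{PR}.
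\end{exa}

\begin{exa}\rm
Let $X=K_{{\bf P}^2}$ and $D=r\,{\bf P}^2$. Then $\W_{X,D}$ extends three copies of the $\W$-algebra of $\mathfrak{gl}(r)$ by three pairs of odd fields of weight $1-3r/2$. Its central charge is $9r^3-6r$.
\end{exa}

\appendix

\section{The proof of Proposition \ref{loc}}\label{app}

Fix the flux of the source. Constants below may depend on it.

Write $1/R_N=\exp(\sum_j\pi_j/ju^j)$, and let $s$ be the generator of $F_i^{**}$ at $v$. The class of $N$ at $v$ is the ray $[s)$, plus the boxes of $F'^{**}/F'$, minus the boxes of $F^{**}/F$. By (\ref{R}), the ray contributes $\pi_1=-\e_2$ and $\pi_2=-\e_2(2s+\e_1-\e_3)$. A box $y$ contributes
\[
\pi_1=0,\qquad\pi_2=2\e_2\e_3,\qquad\pi_3=6\e_2\e_3(y+\e_1/2).
\]

The change of flux adds $c$ to $J_0$, and it adds $cs+\frac12$ to (\ref{L0}). Summing over the two ends, we find that $\sum_vL_0^v$ changes by $\chi(N)$. This proves the last assertion of the proposition. It also allows us to put $z=1$ and to regard $E$ and $\Phi$ as maps to the graded completion.

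Identity (\ref{w1}) for $p=1,u,u^2$ and identity (\ref{w2}) for $p=1,u$ now read
\begin{align}
[e_0,E]&=cE,\qquad[e_1,E]-\e_1Ee_0=[L_0,E]+(c\e_1-\tfrac12)E,\label{A1}\\
[e_2-2H,E]&=2\e_1Ee_1+\e_1^2Ee_0+(\e_1-\e_2)[L_0,E]+{\rm const}\cdot E,\label{A2}\\
[f_0,E]&=(c-\e_1\kappa)E,\qquad[f_1,E]=[L_0,E]+{\rm const}\cdot E.\label{A3}
\end{align}

\medskip
{\it The field $J$.} Let $G=G_S(1)$, so that $E=G\Phi$. We have
\[
[J_1,G]=-\e_1\kappa G,\qquad[L_{-1}-L_0,G]=\e_1J_{-1}G,\qquad[L_1-L_0,G]=-\e_1J_0G .
\]
So (\ref{A1}) and (\ref{A3}) give
\[
[J_{\pm1},\Phi]=c\Phi,\qquad[L_{-1}-L_0,\Phi]=-h_v\Phi,\qquad[L_1-L_0,\Phi]=h'\Phi
\]
for some constant $h'$. The operator $[L_1-L_0,L_{-1}-L_0]=2L_0-L_1-L_{-1}$ must commute with $\Phi$, hence $h'=h_v$. In the same way $[L_{\pm1}-L_0,J_{\pm n}]=\mp n(J_{\pm(n+1)}-J_{\pm n})$ commutes with $\Phi$, by induction on $n\ge1$. Thus $[J_n,\Phi]=c\Phi$ for all $n$.

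\medskip
{\it A relation for $W$.} Put $\mathcal A=W_{-1}-W_0$, $J_\pm=\sum_{n>0}J_{\pm n}$ and $J'=J_--J_{-1}$. From (\ref{rel}) and (\ref{H}),
\[
e_2-2H=2\mathcal A+\frac{\sigma\kappa}2e_1+\frac\sigma2\sum_{n\ge0}\big((2n+1)J_{-n-1}-2nJ_{-n}\big)J_n+{\rm const}.
\]
We know that $[J_n,E]=cE$ for $n\le0$, and that $[J_n,E]=(c-\e_1\kappa)E$ for $n>0$.

Write $\equiv$ for equality modulo the span of $E$ and $G[L_0,\Phi]$. Then $[L_0,E]\equiv-\e_1J_-E$ and $[e_1,E]\equiv-\e_1J'E$. Using $\sigma c=-\e_1\e_2$, we find that the left hand side of (\ref{A2}) is
\[
\equiv2[\mathcal A,E]+\sigma\kappa\e_1J_{-1}E+\frac{\e_1\e_2}2(J_-E-EJ_+),
\]
and that the right hand side is
\[
\equiv2\e_1L_{-1}E+\e_1^2J'E+\sigma\kappa\e_1J_{-1}E+\e_1\e_2J_-E .
\]
On the other hand $[\mathcal A,\log G]=\e_1L_{-1}$ and $[L_{-1},\log G]=-\e_1J'$. So $2[\mathcal A,G]=(2\e_1L_{-1}+\e_1^2J')G$. Therefore, for some constants $c_0,c_1$,
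\begin{equation}\label{A4}
[W_{-1}-W_0,\Phi]=c_0\Phi+c_1[L_0,\Phi]+\frac{\e_1\e_2}4\,\Omega,\qquad\Omega=J_-\Phi+\Phi J_+ .
\end{equation}

\medskip
{\it The field $T$.} Apply ${\rm ad}\,J_n-c$ to (\ref{A4}). This operation kills $\Phi$, and we obtain
\[
n\,[L_{n-1}-L_n,\Phi]=n\,(c_1c+\e_1\e_2\kappa/4)\,\Phi .
\]
The case $n=1$ shows that the constant on the right is $-h_v$. Together with the known formula for $L_{-1}$, this gives $[L_n,\Phi]=[L_0,\Phi]+nh_v\Phi$ for all $n$.

\medskip
{\it The field $W$.} Put $\Psi_n=[W_n,\Phi]$ and $\nabla_m={\rm ad}(L_m-L_0)-mh_v$. For all $m\in\Z$ we have $\nabla_m\Phi=0$ and
\[
\nabla_m[L_0,\Phi]=m[L_0,\Phi]+m^2h_v\Phi,\qquad\nabla_m\Omega=m(\Omega+J_0\Phi)+c\binom m2\Phi .
\]
Apply $\nabla_m$ to (\ref{A4}) and use (\ref{rel}). We find that $(2m+1)\Psi_{m-1}-2m\Psi_m$ is a polynomial in $m$ of degree at most $2$, whose coefficient of $m^2$ is proportional to $\Phi$.

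The map $Q(m)\mapsto(2m+1)Q(m-1)-2mQ(m)$ multiplies the leading coefficient of a polynomial of degree $d$ by $1-2d$, so it is bijective on polynomials. Hence $\Psi_m=Q(m)+\Delta_m$, where $Q$ has the form claimed in the proposition and
\[
(2m+1)\Delta_{m-1}=2m\Delta_m .
\]
Taking $m=0,-1,\dots$ gives $\Delta_m=0$ for all $m<0$. In particular
\[
\Psi_{-1}-3\Psi_{-2}+3\Psi_{-3}-\Psi_{-4}=0 .
\]
Apply $\nabla_1$, which sends $\Psi_n$ to $(2-n)\Psi_{n+1}+n\Psi_n$. The contribution of $Q$ is the third difference of a polynomial of degree at most $2$, so it vanishes. What remains is $3\Delta_0=0$. The recursion now gives $\Delta_m=0$ for all $m$. $\blacksquare$

\end{document}
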